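\documentclass[11pt,oneside,reqno]{amsart}
\usepackage{amssymb,mathrsfs,hyperref}

\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\theoremstyle{plain}
\newtheorem{theo}[defi]{Theorem}
\newtheorem{lemma}[defi]{Lemma}
\newtheorem{coro}[defi]{Corollary}
\newtheorem{prop}[defi]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Sc}{\mathrm{Sc}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\Inj}{\mathrm{Inj}}
\newcommand{\ID}{\mathrm{ID}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Mt}{\widetilde{M}}
\newcommand{\Ah}{\widehat{A}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\Vert #1\Vert}

\title[Scalar curvature, simplicial norms, and Pontryagin numbers]{Scalar Curvature, Simplicial Norms, and Pontryagin Numbers of Aspherical Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

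\begin{abstract}
We prove that, on every closed oriented Riemannian $m$-manifold, the simplicial norm of the Poincar\'e dual of each component of the $\Ah$-class is at most a dimensional constant times $\int_M(\Sc^-)^{m/2}+\Inj(\Mt)^{-m}\Vol(M)$. This removes the spin assumption and the bound on volumes of balls from a theorem of Ma and Yu, and makes their estimate linear. We then show that asphericity cannot replace the injectivity radius. For every Pontryagin number that is not a multiple of the signature, we construct closed aspherical manifolds of scalar curvature at least $-1$ on which this number grows exponentially with the volume. Thus the linear form of Gromov's conjecture on Pontryagin numbers fails in every dimension $4j\geqslant8$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Backgrounds}

A lower bound for scalar curvature says little about local geometry, yet it restricts topology. Two invariants that detect this restriction are the $\Ah$-class and Gromov's simplicial norm \cite{G82}. The simplicial norm $\norm{\beta}_{\ell^1}$ of a real homology class $\beta$ is the infimum of $\sum|a_l|$ over the singular cycles $\sum a_l\Delta_l$ representing $\beta$.

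Let $(M,g)$ be a closed oriented Riemannian $m$-manifold with universal covering $\Mt$ and scalar curvature $\Sc$, and put $\Sc^-=\max\{-\Sc,0\}$. Gromov \cite[\S\,3.A]{G86}, \cite[\S\,3.13]{G23} conjectured that
\begin{equation}\label{gromov1}
\norm{[M]}_{\ell^1}\leqslant C_m\int_M(\Sc^-)^{m/2}dv.
\end{equation}
As recalled in \cite[\S\,1.1]{MY}, he also conjectured that scalar curvature and volume control the Pontryagin numbers of aspherical manifolds. By the \emph{linear form} of this second conjecture, for a Pontryagin number $\mathfrak p$, we mean the analogue of \eqref{gromov1}:
\begin{equation}\label{gromov2}
|\mathfrak p(M)|\leqslant C_{\mathfrak p}\Vol(M)\quad\text{whenever $M$ is aspherical and }\Sc\geqslant-1.
\end{equation}

Ma and Yu \cite[Theorem 1.1]{MY} approached both problems through the components $\Ah^{[i]}(TM)\in H^i(M)$ of the $\Ah$-class. Suppose that $\Mt$ is spin, that $\Sc\geqslant k_0$, that the injectivity radius satisfies $\Inj(\Mt)\geqslant i_0$, and that the balls of radius $i_0$ in $\Mt$ have volume at most $V_0$. They proved that
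\begin{equation}\label{mayu}
\norm{\Ah^{[i]}(TM)\cap[M]}_{\ell^1}\leqslant C_m\big(|k_0|^{m/2}+i_0^{-m}\big)^{m-i+1}V_0^{m-i}\Vol(M).
\end{equation}

Two cases have since been settled. When $\Mt$ is spin and $\Sc>0$, Ma, Wang, Xie, Yu and Zhu showed that the left side of \eqref{mayu} vanishes \cite{MWXYZ1}, and later that all higher $\Ah$-genera vanish \cite{MWXYZ2}. When $i=0$, a preprint of OpenAI \cite{OA} proves \eqref{gromov1} in full. Earlier bounds for $i=0$ in terms of volumes of balls are due to Guth \cite{Gu} and Braun--Sauer \cite{BS}, and \cite{MWYZ} bounds the $\Ah$-genus of a spin manifold using its Neumann isoperimetric constant. For $i>0$ and scalar curvature of arbitrary sign, we know of no improvement of \eqref{mayu}.

In this article we prove a linear estimate in all degrees, and we disprove \eqref{gromov2}.

\subsection{Simplicial norm estimate}

Our first result needs neither a spin condition nor a bound on volumes of balls.

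\begin{theo}\label{A}
For every $m\geqslant2$ there is $C_m>0$ such that every closed oriented Riemannian $m$-manifold $M$ satisfies, for $0\leqslant i\leqslant m$,
\begin{equation}\label{main}
\norm{\Ah^{[i]}(TM)\cap[M]}_{\ell^1}\leqslant C_m\Big(\int_M(\Sc^-)^{m/2}dv+\frac{\Vol(M)}{\Inj(\Mt)^m}\Big).
\end{equation}
\end{theo}

In particular, the product $(|k_0|^{m/2}+i_0^{-m})^{m-i}V_0^{m-i}$ can be deleted from \eqref{mayu}. This product is at least a dimensional constant by \cite{Cr}, so \eqref{main} implies \eqref{mayu}. If $M$ has no conjugate points, the last term of \eqref{main} is zero, and \eqref{gromov2} holds for the $\Ah$-genus.

Both sides of \eqref{main} are invariant under scaling and multiplicative under finite coverings. The left side vanishes unless $4\mid i$ and $m-i\neq1$. In the remaining degrees the first term on the right is needed, as one sees from a product of complex hyperbolic surfaces and a real hyperbolic $(m-i)$-manifold. For $i\geqslant4$ the second term is needed too: use small Ricci-flat K3 surfaces in place of the complex hyperbolic ones. For $i=0$ the result of \cite{OA} is stronger than \eqref{main}.

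\subsection{Pontryagin numbers of aspherical manifolds}

The K3 examples are not aspherical, and \eqref{gromov2} suggests that the last term of \eqref{main} should be unnecessary for aspherical manifolds. Our second result shows that this is false.

\begin{theo}\label{B}
Let $m=4j\geqslant8$, and let $\mathfrak p$ be a rational linear combination of Pontryagin numbers in dimension $m$ that is not a multiple of the signature. There are constants $c,C>0$ and closed oriented aspherical Riemannian $m$-manifolds $M_n$, $n\geqslant1$, with
\begin{equation}
\Sc\geqslant-1,\qquad \Vol(M_n)\leqslant Cn,\qquad |\mathfrak p(M_n)|\geqslant c\,2^n.
\end{equation}
\end{theo}

\begin{coro}\label{Bc}
Let $8\leqslant i\leqslant m$ with $4\mid i$ and $m-i\neq1$. There are closed oriented aspherical Riemannian $m$-manifolds $M_n$ with $\Sc\geqslant-1$, $\Vol(M_n)\leqslant Cn$ and $\norm{\Ah^{[i]}(TM_n)\cap[M_n]}_{\ell^1}\geqslant c\,2^n$.
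\end{coro}

Two questions remain open. We do not decide \eqref{gromov2} for the signature, nor the case $i=4$ of Corollary \ref{Bc}. Also, Theorem \ref{B} excludes every subexponential bound for $|\mathfrak p(M)|$ in terms of the volume, but it does not exclude a bound of faster growth.

\subsection{A $C^0$-stable bound}

For a domain $B$, the Dirichlet isoperimetric constant $\ID(B)$ is the infimum of $\mathrm{Area}(\partial\Sigma)/\Vol(\Sigma)^{(m-1)/m}$ over smooth domains $\Sigma\Subset B$. The proof of Theorem \ref{A} also gives the following.

\begin{theo}\label{C}
Let $M$ be a closed oriented Riemannian manifold of dimension $m\geqslant3$ with $\Mt$ spin. Suppose that $\ID(B(x,r))\geqslant D_0>0$ for some $r>0$ and all $x\in\Mt$. Then
\begin{equation}
\norm{\Ah^{[i]}(TM)\cap[M]}_{\ell^1}\leqslant C_mD_0^{-m}\Big(\int_M(\Sc^-)^{m/2}dv+r^{-m}\Vol(M)\Big).
\end{equation}
\end{theo}

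This removes the bound on volumes of balls from \cite[Theorem 1.2]{MY}, and weakens its asphericity assumption. By Corollary \ref{Bc}, the dependence on $D_0$ cannot be dropped.

\subsection{Techniques}

As in \cite{MY}, we represent $\Ah(TM)\cap[M]$ by the Connes--Moscovici character \cite{CM} of an idempotent of small propagation; see also \cite{MoWu}. Such kernels make sense without a spin structure, an observation due to Mathai--Melrose--Singer \cite{MMS}. We identify the character in the non-spin case by a cut-and-paste argument in the spirit of \cite{KKNO}.

Heat kernel estimates for this character were introduced in \cite{MWXYZ1}. Here there is no global Dirac operator, and hence no global heat kernel. Using Friedrich's modified connection \cite{Fr}, we split the idempotent at scale $t$ into a part dominated by the scalar heat kernel and an error that is small in Hilbert--Schmidt norm. The dominated part is only approximately idempotent, but the resulting errors are summable over dyadic scales. A conformal change then gives the integral bound.

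Theorem \ref{B} starts from a variant of Milnor's plumbing construction \cite{Mi}. It gives manifolds with exponentially large Pontryagin numbers that have $O(n)$ simplices and bounded local geometry away from one vertex. Hyperbolization \cite{G87,DJ} makes them aspherical. The surgery results of Petean and Yun \cite{Pe,PY} show that the exceptional vertex costs no volume. The final use of generators of the bordism ring follows Kotschick \cite{Kot}. None of the results of \cite{MY,MWXYZ1,MWXYZ2,OA} is used in the proofs.

\subsection{Organization of the article}

In \S\,\ref{S2} we prove the small scale index theorem without a spin structure. In \S\,\ref{S3} we deduce Theorems \ref{A} and \ref{C} from a kernel estimate, which is proved in \S\,\ref{S4}. In \S\,\ref{S5} we prove Theorem \ref{B} and Corollary \ref{Bc}.

Laplacians are nonnegative. Unless stated otherwise, manifolds are connected and $C$ depends only on $m$.

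\section{Small scale index theorem}\label{S2}

In this section we extend the small scale index theorem of \cite{MY} to oriented manifolds. We define local spinor kernels in \S\,\ref{S21}, pair them with cocycles in \S\,\ref{S22}, and compute the pairing in \S\,\ref{S23}.

Let $M$ be a closed oriented Riemannian $m$-manifold. Let $X$ be either $M$ or $\Mt$, with deck group $\Gamma$ and a bounded fundamental domain $F$.

\subsection{Spin structures at a given scale}\label{S21}

\begin{defi}
A \emph{spin structure at scale $R$} on $X$ assigns an isomorphism class of spin structures to every connected open set $U\subseteq X$ of diameter at most $R$, compatibly with inclusions and with the action of $\Gamma$.
\end{defi}

\begin{lemma}\label{scale}
Such a structure exists if $X$ is simply connected and spin, or if $R\leqslant\Inj(X)/4$.
\end{lemma}

\begin{proof}
In the first case, restrict the unique spin structure of $X$. In the second, choose $x\in U$ and restrict the unique spin structure of the contractible ball $B(x,4R)$. If also $x'\in U$, then $U\subseteq B(x,2R)\subseteq B(x',4R)$. Since $B(x,2R)$ is contractible, the choice of $x$ does not matter.
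\end{proof}

Now let $m$ be even, fix a spin structure at scale $R$, and put $\eps=R/(100m)$. Let $S^U$ be the spinor bundle of $U$. The automorphisms of a spin structure on a connected set are $\pm1$, so $\mathrm{Hom}(S^U_y,S^U_x)$ depends only on its isomorphism class. If $U$ and $U'$ contain $x,y$ and have diameter at most $R/2$, the two spaces are identified through $U\cup U'$, and these identifications are transitive. We obtain a $\Gamma$-equivariant bundle $\mathscr H_{x,y}$ over $\{d(x,y)<R/4\}$, with composition, trace and Hilbert--Schmidt norm $|\cdot|$.

Let $\mathscr K$ be the space of continuous $\Gamma$-invariant kernels $K(x,y)\in\mathscr H_{x,y}$ of propagation less than $R/4$. In every product below the propagations add up to at most $3(m+3)\eps<R/4$. Hence the product can be computed inside a single set $U$, and the usual algebraic rules apply. We write $e_\pm$ for the pointwise projections onto the half-spinors.

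Let $\mathscr P_r$ be the space of Schwartz functions whose Fourier transform is supported in $[-r,r]$. Given $x\in X$, choose a smooth connected domain
\begin{equation}\label{omega}
B(x,R/8)\subseteq\Omega\Subset B(x,R/4).
\end{equation}
By doubling a slightly larger domain, embed $\Omega$ isometrically in a closed spin manifold $N$, with Dirac operator $D_N$. For $\psi\in\mathscr P_r$ with $r<R/8$, set $\psi(D)(x,y)=\psi(D_N)(x,y)$. By finite propagation speed \cite{CGT}, this does not depend on the choices. It defines a smooth kernel $\psi(D)\in\mathscr K$ of propagation at most $r$, and $\psi\mapsto\psi(D)$ is multiplicative.

\subsection{Cyclic cocycles}\label{S22}

Let $k\leqslant m$ be even. A \emph{$k$-cocycle} is a smooth, real, alternating, $\Gamma$-invariant function $\varphi$, defined on the tuples in $X^{k+1}$ of diameter at most $R$, such that $\sum_l(-1)^l\varphi(x_0,\dots,\widehat{x}_l,\dots,x_{k+1})=0$. It determines an Alexander--Spanier class $[\varphi]\in H^k(M;\R)$. Put
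\begin{equation}
\tau_\varphi(K_0,\dots,K_k)=\int_{F\times X^k}\Tr\big[K_0(x_0,x_1)\cdots K_k(x_k,x_0)\big]\varphi(x_0,\dots,x_k),
\end{equation}
and abbreviate $\tau_\varphi(K,\dots,K)$ to $\tau_\varphi[K]$. The form $\tau_\varphi$ is invariant under cyclic permutations, and the cocycle identity gives
\begin{equation}\label{hoch}
\sum_{l=0}^k(-1)^l\tau_\varphi(K_0,\dots,K_lK_{l+1},\dots,K_{k+1})=\tau_\varphi(K_{k+1}K_0,K_1,\dots,K_k).
\end{equation}
We may add $e_-$ to any of $K_1,\dots,K_{k+1}$ in \eqref{hoch}, viewing $e_-$ as a kernel concentrated on the diagonal. An argument of $\tau_\varphi$ equal to $e_-$ contributes zero, because $\varphi$ is alternating.

We need the transgression formula for elements that are not exactly idempotent.

\begin{lemma}\label{trans}
Let $A=A_\theta$ be a smooth path in a finite dimensional space of kernels of propagation at most $3\eps$. Put
\begin{equation*}
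p=e_-+A,\quad Z=p^2-p,\quad T=\dot pp-p\dot p,\quad Y=\dot Z+\dot pZ+3Z\dot p-2p\dot Z.
\end{equation*}
Then, with $Z$ in the slot numbered $l$,
\begin{equation}\label{transeq}
\frac1{k+1}\frac{d}{d\theta}\tau_\varphi[A]=-\tau_\varphi(Y,A,\dots,A)-\sum_{l=1}^k(-1)^l\tau_\varphi(T,A,\dots,Z,\dots,A).
\end{equation}
\end{lemma}

\begin{proof}
The left side equals $\tau_\varphi(\dot p,A,\dots,A)$. From $\dot Z=\dot pp+p\dot p-\dot p$ we get $p\dot pp=p\dot Z-Z\dot p$, and hence
\[
[T,p]=\dot pp^2-2p\dot pp+p^2\dot p=\dot p+Y.
\]
Now apply \eqref{hoch} to $(T,p,\dots,p)$, substitute $p^2=p+Z$, and use $\sum_{l=1}^k(-1)^l=0$.
\end{proof}

\subsection{The index formula}\label{S23}

Call $\sigma\in\mathscr P_\eps$ \emph{admissible} if it is real and even, and $\sigma(0)=1$. For $t>0$ put
\begin{equation}\label{idem}
I(\sigma,t)=\sigma^2(D)(e_+-e_-)+e_+\Big(\frac{\sigma(1-\sigma^2)}{t\lambda}\Big)(D)\,e_-+e_-(t\lambda\sigma)(D)\,e_+,
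\end{equation}
where $\lambda$ is the real variable. By the Paley--Wiener theorem the functions in \eqref{idem} lie in $\mathscr P_{3\eps}$. Direct multiplication shows that $e_-+I(\sigma,t)$ is idempotent. On a spin manifold it is the idempotent that Connes and Moscovici attach to $tD^+$ and its parametrix $\big(\frac{1-\sigma}{t\lambda}\big)(D)$.

\begin{theo}\label{index}
There are constants $c_{m,k}\neq0$, depending only on $m$ and $k$, such that for every admissible $\sigma$, every $t>0$ and every $k$-cocycle $\varphi$,
\begin{equation}\label{indexeq}
\tau_\varphi[I(\sigma,t)]=c_{m,k}\big\langle[\varphi],\Ah^{[m-k]}(TM)\cap[M]\big\rangle.
\end{equation}
\end{theo}

\begin{proof}
Admissible functions form a convex set, so Lemma \ref{trans} with $Z=0$ shows that the left side does not depend on $\sigma$ or $t$. We may therefore make the propagation as small as we wish and work on $X=M$. If $M$ is spin, \eqref{indexeq} is then the localized index theorem \cite[Theorem 3.9]{CM} for the Dirac operator.

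In general, let $\omega$ be a closed form representing $[\varphi]$. For a closed oriented Riemannian $m$-manifold $(N,g)$, possibly disconnected, and a smooth map $f\colon N\to M$, set
\[
\delta(N,g,f)=\tau_{f^*\varphi}[I(\sigma,1)]-c_{m,k}\int_N\Ah(TN,\nabla^{TN})\wedge f^*\omega,
\]
where $\sigma$ has sufficiently small propagation. This vanishes if $N$ is spin. It is also the integral of a function whose value at $x$ depends only on $g$ and $f$ in a small ball about $x$.

Suppose that $(N',g',f')$ arises from $(N,g,f)$ by replacing a compact domain $Y$ with a domain $Y'$, leaving the data unchanged near the closure of $N\setminus Y$. Extend $g$ and $f$ from a neighbourhood of $Y$ to the double $\overline Y\cup Y$, using the folding map for $f$. The same replacement gives data on $\overline Y\cup Y'$. By locality,
\[
\delta(N')-\delta(N)=\delta(\overline Y\cup Y')-\delta(\overline Y\cup Y).
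\]
So $\delta(N')=\delta(N)$ whenever $\overline Y\cup Y'$ and $\overline Y\cup Y$ are spin.

First take $Y=Y'$ to be a disc. By a partition of unity, any change of metric and any homotopy of $f$ is a finite sequence of changes supported in discs. Thus $\delta$ depends only on $N$ and the homotopy class of $f$. Next take $Y=S^l\times D^{m-l}$ and $Y'=D^{l+1}\times S^{m-l-1}$. The two closed manifolds are then $S^m$ and $S^l\times S^{m-l}$, so $\delta$ is invariant under oriented surgeries over $M$.

Hence $\delta$ is a homomorphism on $\Omega_m^{\mathrm{SO}}(M)$ that vanishes on the image of $\Omega_m^{\mathrm{Spin}}(M)$. These groups are rationally isomorphic, so $\delta=0$. Taking $f=\mathrm{id}_M$ gives \eqref{indexeq}.
\end{proof}

\section{Simplicial norm estimates}\label{S3}

In this section we prove Theorems \ref{A} and \ref{C}. In \S\,\ref{S31} we state a version that assumes a heat kernel bound, together with the kernel estimate behind it. We prove this version in \S\,\ref{S32}, and reduce to it by a conformal change in \S\,\ref{S33}.

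\subsection{An estimate under a heat kernel bound}\label{S31}

\begin{theo}\label{heat}
Let $M$ be a closed oriented Riemannian manifold of even dimension $m$. Suppose that
\begin{enumerate}
\item $\Mt$ has a spin structure at scale $1$, and $\Sc\geqslant-4$;
\item on every unit ball of $\Mt$, the Dirichlet heat kernel of $L=\Delta+\frac14\Sc+1$ is at most $\kappa u^{-m/2}$ at all times $u>0$.
\end{enumerate}
Then $\norm{\Ah^{[i]}(TM)\cap[M]}_{\ell^1}\leqslant C\kappa\Vol(M)$ for all $i$.
\end{theo}

We keep these hypotheses until the end of \S\,\ref{S32}, with $X=\Mt$, $R=1$ and $V=\Vol(M)$. For $K\in\mathscr K$, put
\[
\norm{K}_2^2=\int_{F\times\Mt}|K(x,y)|^2=\int_{\Mt\times F}|K(x,y)|^2,
\]
and let $\norm{K}_+$ be the norm on $L^2(\Mt)$ of the operator with scalar kernel $|K(x,y)|$. This norm is submultiplicative. Estimating one row or one column at a time, we get
\begin{equation}\label{ideal}
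\norm{KK'}_2,\ \norm{K'K}_2\leqslant\norm{K}_2\norm{K'}_+,\qquad \norm{K\psi(D)}_2\leqslant\norm{K}_2\sup|\psi|.
\end{equation}
For the last inequality, with $K$ and $\psi(D)$ of propagation at most $3\eps$, note that each row is computed in a single closed spin manifold $N$.

Let $|\varphi|\leqslant1$ and $a\neq b$. Cut the cyclic product of the $|K_l|$ just before $K_a$ and just before $K_b$. The Cauchy--Schwarz inequality and \eqref{ideal} give
\begin{equation}\label{holder}
|\tau_\varphi(K_0,\dots,K_k)|\leqslant\norm{K_a}_2\norm{K_b}_2\prod_{l\neq a,b}\norm{K_l}_+.
\end{equation}

Let $\mathscr G$ be the algebra of functions
\begin{equation}\label{mix}
\phi(\lambda)=\int e^{-a\lambda^2+b\lambda}d\nu(a,b),
\end{equation}
where $\nu$ is a finite signed measure with compact support in $(0,\infty)\times\R$. We call a family $(\psi_t)_{0<t\leqslant1}$ in $\mathscr P_{3\eps}$ \emph{Gaussian} if there is $\phi\in\mathscr G$ such that, for every $N$,
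\[
\sup_\lambda(1+\lambda^2)^N|\psi_t(\lambda)-\phi(t\lambda)|\leqslant C_Nt^N.
\]
The following estimate is proved in \S\,\ref{S4}.

\begin{prop}\label{kernel}
For a Gaussian family $(\psi_t)$ we can write $\psi_t(D)=A_t+E_t$, where $A_t,E_t\in\mathscr K$ have propagation at most $3\eps$ and
\begin{equation}\label{kerneleq}
\norm{A_t}_+\leqslant C,\qquad\norm{A_t}_2\leqslant Ct^{-2m}\sqrt{\kappa V},\qquad\norm{E_t}_2\leqslant Ct^{2m+1}\sqrt{\kappa V}.
\end{equation}
Here $C$ depends only on $m$ and on the family.
\end{prop}

We have no uniform bound for $\norm{E_t}_+$. The argument below avoids this by letting only one error factor appear at a time.

\subsection{Summation over scales}\label{S32}

Fix an even cutoff $\chi\in C_c^\infty(-\eps,\eps)$ equal to $1$ near $0$. For a Schwartz function $\phi$, define $\phi^\flat\in\mathscr P_\eps$ by $\widehat{\phi^\flat}=\chi\widehat\phi$. Then
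\begin{equation}\label{trunc}
\phi(t\,\cdot)^\flat-\phi(t\,\cdot)=O(t^\infty)\quad\text{in the Schwartz topology},
\end{equation}
uniformly for $\phi$ in bounded sets.

\begin{proof}[Proof of Theorem \ref{heat}]
We may assume that $k=m-i$ is even. By Gromov's duality principle and mapping theorem \cite[\S\S\,1.1, 3.1]{G82}, the simplicial norm of $\beta\in H_k(M;\R)$ is the supremum of $\langle[c],\beta\rangle$ over alternating invariant cocycles $c\colon\Gamma^{k+1}\to[-1,1]$. Choose $\rho\in C_c^\infty(\Mt)$ with $\rho\geqslant0$ and $\sum_\gamma\rho(\gamma^{-1}x)=1$. Then
\[
\varphi(x_0,\dots,x_k)=\sum c(\gamma_0,\dots,\gamma_k)\rho(\gamma_0^{-1}x_0)\cdots\rho(\gamma_k^{-1}x_k)
\]
is a $k$-cocycle with $|\varphi|\leqslant1$ and $[\varphi]=[c]$. By Theorem \ref{index}, it suffices to bound the common value $\Theta$ of the numbers $\tau_\varphi[I(\sigma,t)]$ by $C\kappa V$.

\emph{Step 1: choice of idempotents.} Put
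\[
\Phi(\lambda)=e^{-\lambda^2}\frac{\sinh\lambda}{\lambda}=\frac12\int_{-1}^1e^{-\lambda^2+b\lambda}db.
\]
The functions $\Phi$, $\lambda\Phi$ and $\Phi'$ lie in $\mathscr G$. Since $(1-\Phi(\lambda))/\lambda=-\int_0^1\Phi'(v\lambda)dv$, multiplication by $(1-\Phi)/\lambda$ preserves $\mathscr G$. The same statements hold for $\Phi(\lambda/2)$. Fix an admissible $\sigma_*$ and set
\[
\sigma_t=\Phi(t\,\cdot)^\flat+\big(1-\Phi(t\,\cdot)^\flat(0)\big)\sigma_*.
\]
This function is admissible, and $\sigma_t-\Phi(t\,\cdot)=O(t^\infty)$ by \eqref{trunc}. Consequently, for $\sigma,\sigma',\sigma''$ chosen from $\{\sigma_t,\sigma_{t/2}\}$, the families
\begin{equation}\label{families}
\sigma,\qquad\sigma\sigma',\qquad t\lambda\sigma,\qquad\sigma\frac{1-\sigma'}{t\lambda},\qquad\sigma\sigma''\frac{1-\sigma'}{t\lambda}
\end{equation}
are Gaussian. They depend only on $m$. If $k=0$, then $|\Theta|\leqslant\norm{\sigma_1(D)}_2^2\leqslant C\kappa V$ by \eqref{idem} and \eqref{kerneleq}. So we assume $k\geqslant2$.

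For $0\leqslant\theta\leqslant1$ put
\[
I_{t,\theta}=I\big((1-\theta)\sigma_t+\theta\sigma_{t/2},\ t/(1+\theta)\big),\qquad\text{so that}\quad I_{t,1}=I_{t/2,0}.
\]
By \eqref{idem}, $I_{t,\theta}$ is a finite sum of terms $\beta(\theta)e'\psi_t(D)e''$. Here $\beta$ is a fixed smooth function, $e',e''\in\{e_\pm\}$, and $\psi_t$ is one of the families \eqref{families}. Applying Proposition \ref{kernel} to each $\psi_t$, we obtain
\[
I_{t,\theta}=A_{t,\theta}+E_{t,\theta},
\]
where both summands and their $\theta$-derivatives satisfy \eqref{kerneleq}.

\emph{Step 2: passing from scale $t$ to scale $t/2$.} Drop the subscripts, and put $P=e_-+I$ and $p=e_-+A=P-E$. Since $P^2=P$,
\[
Z=p^2-p=E-pE-EP.
\]
The families \eqref{families} are uniformly bounded. So \eqref{ideal}, applied to this identity and its derivative, gives $\norm{Z}_2+\norm{\dot Z}_2\leqslant Ct^{2m+1}\sqrt{\kappa V}$. In the notation of Lemma \ref{trans}, the same bound holds for $\norm{Y}_2$, and $\norm{T}_+\leqslant C$.

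Because $k\geqslant2$, every term on the right of \eqref{transeq} has one argument equal to $Y$ or $Z$ and another equal to $A$. We apply \eqref{holder} with the norm $\norm{\cdot}_2$ on these two arguments, and integrate in $\theta$. This gives
\[
\big|\tau_\varphi[A_{t,1}]-\tau_\varphi[A_{t,0}]\big|\leqslant Ct\kappa V.
\]
Next, $A_{t,1}-A_{t/2,0}=E_{t/2,0}-E_{t,1}$. Changing one argument at a time and using \eqref{holder}, we get the same bound for $|\tau_\varphi[A_{t/2,0}]-\tau_\varphi[A_{t,1}]|$. Finally, $|\tau_\varphi[A_{1,0}]|\leqslant C\kappa V$. Summing over dyadic scales yields
\begin{equation}\label{dyadic}
|\tau_\varphi[A_{t,0}]|\leqslant C\kappa V\qquad\text{for all }t=2^{-n}.
\end{equation}

\emph{Step 3: the limit.} Only finitely many translates of $F$ lie within distance $1$ of $F$. Splitting a kernel into the corresponding blocks shows that $\norm{K}_+\leqslant C(M)\norm{K}_2$ for $K\in\mathscr K$, with a constant depending on $M$. Hence $\norm{I_{t,0}}_+\leqslant C'(M)$. Changing one argument at a time again gives $|\Theta-\tau_\varphi[A_{t,0}]|\leqslant C''(M)t$. Letting $t\to0$ in \eqref{dyadic}, we conclude that $|\Theta|\leqslant C\kappa V$.
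\end{proof}

\subsection{A conformal change}\label{S33}

\begin{lemma}\label{conf}
Let $m\geqslant3$, and suppose that $\ID(B(x,r))\geqslant D_0$ for all $x\in\Mt$. There is a conformal metric $h\geqslant100r^{-2}g$ on $M$ with $\Sc_h\geqslant-1$ and
\[
\Vol(M,h)\leqslant C\Big(\int_M(\Sc_g^-)^{m/2}dv_g+r^{-m}\Vol(M,g)\Big),
\]
such that on every unit $h$-ball of $\Mt$ the Dirichlet heat kernel of $\Delta_h+\frac14(\Sc_h+1)$ is at most $CD_0^{-m}u^{-m/2}$ at all times $u>0$.
\end{lemma}

\begin{proof}
Put $a=4(m-1)/(m-2)\leqslant8$. Choose a smooth function $W$ with $50r^{-2}\leqslant W-\Sc_g^-\leqslant51r^{-2}$. The constants $(2\min W)^{(m-2)/4}$ and $(2\max W)^{(m-2)/4}$ are a subsolution and a supersolution of
\begin{equation}\label{yam}
a\Delta_gw-2Ww+w^{(m+2)/(m-2)}=0.
\end{equation}
So there is a smooth solution $w$ between them. The metric $h=w^{4/(m-2)}g$ satisfies $h\geqslant100r^{-2}g$, and
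\begin{equation}\label{sch}
\Sc_h+1=(\Sc_g+2W)w^{-4/(m-2)}\geqslant Ww^{-4/(m-2)}>0.
\end{equation}
Multiply \eqref{yam} by $w$ and integrate. By H\"older's inequality,
\[
\Vol(M,h)\leqslant2\int_MWw^2dv_g\leqslant2\norm{W}_{L^{m/2}(g)}\Vol(M,h)^{(m-2)/m},
\]
which gives the volume bound.

Let $f$ be smooth with compact support in a unit $h$-ball of $\Mt$. This ball lies in a $g$-ball of radius $r$. With $q=2m/(m-2)$, the isoperimetric inequality therefore gives the Sobolev inequality
\[
\norm{f}_{L^q(h)}^2=\norm{wf}_{L^q(g)}^2\leqslant CD_0^{-2}\int|\nabla(wf)|_g^2dv_g.
\]
Using $\Sc_g+W\geqslant0$, the covariance of the conformal Laplacian, and \eqref{sch}, we find
\begin{align*}
a\int|\nabla(wf)|_g^2dv_g&\leqslant\int\big(a|\nabla(wf)|_g^2+(\Sc_g+W)w^2f^2\big)dv_g\\
&=\int\big(a|\nabla f|_h^2+(\Sc_h+Ww^{-4/(m-2)})f^2\big)dv_h\\
&\leqslant8\int\big(|\nabla f|_h^2+\tfrac14(\Sc_h+1)f^2\big)dv_h.
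\end{align*}
The last integral is a Dirichlet form, since its potential is positive. For a Dirichlet form $\mathcal E$, the inequality $\norm{f}_{L^q}^2\leqslant c\,\mathcal E(f)$ implies that the heat kernel is at most $Cc^{m/2}u^{-m/2}$ \cite[Theorem 2.4.2]{Da}. This proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorems \ref{A} and \ref{C}]
For $m=2$, Theorem \ref{A} follows from the Gauss--Bonnet formula and $\norm{[M]}_{\ell^1}=2\max\{-\chi(M),0\}$. So let $m\geqslant3$.

For Theorem \ref{A}, take any $r<\Inj(\Mt)/2$. By Croke's inequality \cite[Theorem 11]{Cr}, every ball of radius $r$ in $\Mt$ satisfies $\ID\geqslant D_0$, where $D_0>0$ depends only on $m$. In either theorem, let $h$ be the metric of Lemma \ref{conf}. A set of $h$-diameter at most $1$ has $g$-diameter at most $r/10$. So $(\Mt,h)$ has a spin structure at scale $1$ by Lemma \ref{scale}. If $m$ is even, Theorem \ref{heat} applies to $(M,h)$ with $\kappa=CD_0^{-m}$, and gives
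\begin{equation}\label{final}
\norm{\Ah^{[i]}(TM)\cap[M]}_{\ell^1}\leqslant CD_0^{-m}\Vol(M,h).
\end{equation}

If $m$ is odd, fix a closed oriented hyperbolic $3$-manifold $H$, scaled to have scalar curvature $-1$. The universal covering of $(M,h)\times H$ inherits a spin structure at scale $1$, and on it
\[
L=\big(\Delta_h+\tfrac14(\Sc_h+1)\big)+\Delta_H+\tfrac12.
\]
The heat kernel of $\widetilde H$ is at most $(4\pi u)^{-3/2}$. So Theorem \ref{heat} applies to the product, again with $\kappa=CD_0^{-m}$. Now $H$ is parallelizable, $\norm{[H]}_{\ell^1}>0$, and $\norm{\beta\times[H]}_{\ell^1}\geqslant\norm{\beta}_{\ell^1}\norm{[H]}_{\ell^1}$ for every class $\beta$ \cite[\S\,1.1]{G82}. Hence \eqref{final} holds in this case too.

The volume bound of Lemma \ref{conf} now gives Theorem \ref{C}. Letting $r\to\Inj(\Mt)/2$ gives Theorem \ref{A}.
\end{proof}

\section{Kernel estimates}\label{S4}

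In this section we prove Proposition \ref{kernel}, under the hypotheses of Theorem \ref{heat}. We estimate shifted Dirac operators on a small domain in \S\,\ref{S41}, and construct the decomposition in \S\,\ref{S42}.

\subsection{Shifted Dirac operators}\label{S41}

Fix $x\in\Mt$ and a domain $\Omega$ as in \eqref{omega}. For $s\in\R$, let $H_s\geqslant0$ be the operator $(D-s)^2$ on $\Omega$ with Dirichlet boundary conditions. Clifford multiplication $c(v)$ is skew-adjoint, so Friedrich's connection $\nabla^s_v=\nabla_v+s\,c(v)$ is unitary. We have $(\nabla^s)^*\nabla^s=\nabla^*\nabla-2sD+ms^2$, and the Lichnerowicz formula becomes
\[
(D-s)^2=(\nabla^s)^*\nabla^s+\tfrac14\Sc-(m-1)s^2.
\]
Put $\Lambda=(m-1)s^2+2$, and let $L_\Omega$ be $L$ with Dirichlet boundary conditions. The domination of heat semigroups that follows from Kato's inequality \cite{HSU} gives
\begin{equation}\label{dom}
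|e^{-uH_s}(x,y)|\leqslant Ce^{u(\Lambda-1)}e^{-uL_\Omega}(x,y)\leqslant Ce^{u(\Lambda-1)}e^{-u\Delta}(x,y).
\end{equation}
Here $e^{-u\Delta}$ is the scalar heat kernel of $\Mt$, and the last step uses $\Sc\geqslant-4$.

The wave equation for $(D-s)^2$ has unit propagation speed. So for every even $\psi\in\mathscr P_{6\eps}$,
\begin{equation}\label{wave}
\psi(D-s)(x,\cdot)=\psi(\sqrt{H_s})(x,\cdot).
\end{equation}

\begin{lemma}\label{rows}
For every rapidly decreasing function $f$ on $[0,\infty)$, and every $\psi\in\mathscr P_{3\eps}$,
\begin{align}
\norm{f(\sqrt{H_s})(x,\cdot)}_{L^2}&\leqslant C\sqrt\kappa\,\sup_{\lambda\geqslant0}(\Lambda+\lambda^2)^m|f(\lambda)|,\label{row1}\\
\norm{\psi(D)(x,\cdot)}_{L^2}&\leqslant C\sqrt\kappa\,\sup_{\lambda\in\R}(1+\lambda^2)^m|\psi(\lambda)|.\label{row2}
\end{align}
\end{lemma}

\begin{proof}
We have $\norm{e^{-uL_\Omega}(x,\cdot)}_{L^2}^2=e^{-2uL_\Omega}(x,x)\leqslant\kappa u^{-m/2}$. Writing $(\Lambda+H_s)^{-m}$ as a Laplace transform and using \eqref{dom}, we obtain
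\[
\norm{(\Lambda+H_s)^{-m}(x,\cdot)}_{L^2}\leqslant C\sqrt\kappa\int_0^\infty u^{m-1-m/4}e^{-u}du\leqslant C\sqrt\kappa.
\]
The spectral theorem now gives \eqref{row1}.

For \eqref{row2} we may assume that $\psi$ is even or odd. Then $|\psi|^2\in\mathscr P_{6\eps}$ is even, and \eqref{wave} gives
\[
\norm{\psi(D)(x,\cdot)}_{L^2}^2=\Tr\,|\psi|^2(D)(x,x)=\Tr\,|\psi|^2(\sqrt{H_0})(x,x)=\norm{\psi(\sqrt{H_0})(x,\cdot)}_{L^2}^2.
\]
Apply \eqref{row1} with $s=0$.
\end{proof}

\subsection{The decomposition}\label{S42}

\begin{proof}[Proof of Proposition \ref{kernel}]
Let $\phi$ and $\nu$ be as in \eqref{mix}. For $(a,b)$ in the support of $\nu$, put $G(\lambda)=e^{-at^2\lambda^2}$ and $s=b/(2at)$. Then $|s|\leqslant C/t$, and
\[
\phi(t\lambda)=\int e^{b^2/4a}G(\lambda-s)d\nu(a,b).
\]
Define $\psi_t'\in\mathscr P_\eps$ by the same formula with $G^\flat$ in place of $G$. By \eqref{trunc} and the definition of a Gaussian family, $\sup(1+\lambda^2)^m|\psi_t-\psi_t'|=O(t^\infty)$. So \eqref{row2} gives
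\[
\norm{(\psi_t-\psi'_t)(D)(x,\cdot)}_{L^2}\leqslant C\sqrt\kappa\,t^{2m+1}.
\]
By \eqref{wave},
\[
G^\flat(D-s)(x,\cdot)=e^{-at^2H_s}(x,\cdot)+(G^\flat-G)(\sqrt{H_s})(x,\cdot).
\]
Note that $t^2\Lambda\leqslant C$. By \eqref{dom}, the first term is pointwise at most $Ce^{-at^2\Delta}(x,\cdot)$. By \eqref{row1} and \eqref{trunc}, the second has $L^2$-norm at most $C\sqrt\kappa\,t^{2m+1}$. Integrating against $\nu$, we conclude that for every $x$,
\begin{equation}\label{excess}
\big\Vert\max\big\{|\psi_t(D)(x,\cdot)|-\mathcal F_t(x,\cdot),\,0\big\}\big\Vert_{L^2}\leqslant C\sqrt\kappa\,t^{2m+1},
\end{equation}
where $\mathcal F_t=C\int e^{-at^2\Delta}d|\nu|(a,b)$.

The kernel $\mathcal F_t$ is $\Gamma$-invariant and does not depend on the domains $\Omega$. Its operator norm on $L^2(\Mt)$ is at most $C$. Define, pointwise,
\[
A_t=\psi_t(D)\min\{1,\mathcal F_t/|\psi_t(D)|\},\qquad E_t=\psi_t(D)-A_t,
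\]
with $A_t=0$ where $\psi_t(D)=0$. The three bounds in \eqref{kerneleq} follow, in order, from $|A_t|\leqslant\mathcal F_t$, from $|A_t|\leqslant|\psi_t(D)|$ and \eqref{row2}, and from \eqref{excess}.
\end{proof}

\section{Aspherical manifolds with large Pontryagin numbers}\label{S5}

In this section we prove Theorem \ref{B}. We construct simply connected examples in \S\,\ref{S51}, make them aspherical in \S\,\ref{S52}, and find the metrics in \S\,\ref{S53}.

Let $m=4j\geqslant8$. A sequence of compact PL $m$-manifolds has \emph{linear complexity} if its $n$-th member has a triangulation with at most $Cn$ simplices, in which every vertex lies in at most $C$ simplices. We write $s_l\in H^{4l}$ for the $l$-th Newton polynomial in the rational Pontryagin classes.

\subsection{A chain of handles}\label{S51}

\begin{prop}\label{chain}
There are closed oriented $3$-connected smooth $m$-manifolds $P_n=W_n\cup D^m$, and a class $\alpha_j\in\Omega_m^{\mathrm{SO}}\otimes\Q$, such that the $W_n$ have linear complexity, $[P_n]=2^n\alpha_j$, the signature of $\alpha_j$ is zero, and $s_j(\alpha_j)\neq0$.
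\end{prop}

\begin{proof}
Put $q=m-4$. For $d\in\{4,q\}$, there is a fibre homotopically trivial PL block bundle $\xi_d$ over $S^d$, with fibre $D^{m-d}$, which is stably a vector bundle and has $p_{d/4}(\xi_d)\neq0$. Indeed, $G_l/\widetilde{PL}_l\simeq G/PL$ for $l\geqslant3$ \cite{RS}, and the maps $\pi_d(G/PL)\to\pi_d(BPL)\leftarrow\pi_d(BO)$ are rational isomorphisms. (For $m=8$ one can take vector bundles with zero Euler class.) Let $h_d$ be a PL automorphism of $S^{d-1}\times D^{m-d}$ that clutches $\xi_d$.

Let $\mathsf T$ be the unit translation of $\R^{m-1}$ in the first coordinate. Choose a small standard PL $q$-disc, let $B_0$ be its boundary, and put $B_l=\mathsf T^lB_0$. Join one meridian $4$-disc of $B_0$ and two meridian $4$-discs of $B_{-1}$ by thin bands. By general position, we obtain a $4$-disc whose translates are disjoint and whose boundary $A_0$ misses all the $B_l$. Put $A_l=\mathsf T^lA_0$. With suitable orientations,
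\[
\mathrm{lk}(A_l,B_l)=1,\qquad\mathrm{lk}(A_l,B_{l-1})=2,
\]
and all other linking numbers vanish. Frame each sphere by the disc that it bounds.

Take a box $[-c,n+c]\times[-c,c]^{m-2}\times[-1,0]$, where $c$ is a fixed large integer. To its top face attach $4$-handles along $A_1,\dots,A_n$ and $q$-handles along $B_1,\dots,B_n$. Use the given framings, except that the attaching map along $A_1$ is composed with $h_4$, and the one along $B_n$ with $h_q$. Call the result $V_n$. The framed link has a $\mathsf T$-invariant triangulation, and only four attaching maps occur up to translation. So the $V_n$ have linear complexity.

The manifold $V_n$ is homotopy equivalent to a wedge of spheres $a_1,\dots,a_n$ of dimension $4$ and $b_1,\dots,b_n$ of dimension $q$. The intersection numbers $a_l\cdot b_{l'}$ are the linking numbers above, up to a common sign. If $m=8$, then also $a_l\cdot a_{l'}=b_l\cdot b_{l'}=0$. Hence the intersection pairing is unimodular, with signature zero. The boundary $\partial V_n$ is simply connected, so it is a homotopy sphere.

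The stable tangent bundle of $V_n$ is trivial on each of these spheres, except that it is $\xi_4$ on $a_1$ and $\xi_q$ on $b_n$. It is therefore a vector bundle, and $V_n$ is smoothable \cite{HM}. Let $x$ and $y$ be the members of the dual basis that correspond to $a_1$ and $b_n$. The total Pontryagin class is $1+c_1x+c_2y$, where $c_1,c_2\neq0$ do not depend on $n$. After coning off $\partial V_n$, the Poincar\'e dual of $x$ is $\pm\sum_l(-2)^{l-1}b_l$. So the product $xy$ evaluates to $\pm2^{n-1}$ on the fundamental class. If $m=8$, then $x^2=y^2=0$.

Let $W_n$ be the boundary connected sum of $|\Theta_{m-1}|$ copies of the smoothed $V_n$, where $\Theta_{m-1}$ is the finite group of homotopy spheres. Its boundary is the standard sphere, so $P_n=W_n\cup D^m$ is smooth. Cup products of classes of positive degree vanish in $P_n$ below the top degree. Hence the only monomials in the $s_l$ that can give nonzero numbers are $s_1s_{j-1}$ and $s_j$. For a suitable orientation, $s_1s_{j-1}[P_n]=c_32^n$, where $c_3\neq0$ does not depend on $n$.

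The total $L$-class is $\exp(\sum\ell_ls_l)$, and each $\ell_l$ is a nonzero multiple of a Bernoulli number $B_{2l}\neq0$. The signature theorem therefore reads
\[
0=\ell_js_j[P_n]+\eta\,\ell_1\ell_{j-1}s_1s_{j-1}[P_n],
\]
where $\eta=\frac12$ if $j=2$ and $\eta=1$ otherwise. So $s_j[P_n]$ is also a fixed nonzero multiple of $2^n$. The proposition follows.
\end{proof}

\subsection{Hyperbolization}\label{S52}

We use Gromov's hyperbolization \cite[\S\,3.4]{G87} in the form given by Davis and Januszkiewicz \cite[\S\S\,1, 4]{DJ}. There is a compact PL $m$-manifold with corners $\mathcal X$, locally modelled on the simplex $\Delta^m$, and a face-preserving map $\mathcal X\to\Delta^m$ with the following property. Let $K$ be a triangulated closed oriented PL $m$-manifold, with barycentric subdivision $K'$. Form the fibre product $a(K)$ of $\mathcal X\to\Delta^m$ and the folding map $K'\to\Delta^m$. This replaces each top simplex of $K'$ with a copy of $\mathcal X$. Then $a(K)$ is a closed oriented aspherical PL manifold. The projection $a(K)\to K$ has degree one, and it pulls the stable tangent bundle of $K$ back to that of $a(K)$.

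\begin{prop}\label{hyp}
There are closed oriented smooth $m$-manifolds $M_n$ and $Q_n$ such that $M_n$ is aspherical, $Q_n$ is $3$-connected, $[M_n]=2^n\alpha_j$ in $\Omega_m^{\mathrm{SO}}\otimes\Q$, and the manifolds $M_n\#Q_n$ have linear complexity.
\end{prop}

\begin{proof}
Triangulate $P_n$ as $K=W_n\cup(v*\partial W_n)$, where $v$ is a cone point, and let $M_n=a(K)$. Its stable tangent bundle is pulled back from $P_n$. So $M_n$ is smoothable, and it has the same Pontryagin numbers as $P_n$.

Fix a triangulation of $\mathcal X$ in which the faces are subcomplexes. We choose it so that the link of each corner point is identified, respecting faces, with a subdivision of $\Delta^{m-1}$. This triangulates $M_n$ with at most $Cn$ simplices. Every vertex of $K'$ other than $v$ lies in a bounded number of simplices. So the same holds for every vertex of $M_n$ that does not lie over $v$.

The number of vertices over $v$ is at most the number of corner points of $\mathcal X$. The link of each of them is isomorphic to a subdivision of $\partial W_n$ in which every simplex is cut into a bounded number of pieces. Extend this subdivision over $W_n$ by coning, one skeleton at a time. Now replace the star of each vertex over $v$ with a copy of the subdivided $W_n$, and subdivide barycentrically.

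The resulting manifolds have linear complexity. Each removed star is a PL ball. So they are PL homeomorphic to $M_n\#Q_n$, where $Q_n$ is a connected sum of copies of $P_n$ and $\overline{P_n}$.
\end{proof}

\subsection{Metrics of small volume}\label{S53}

For a closed manifold $N$, let $\mathcal V(N)$ be the infimum of the volumes of metrics with $\Sc\geqslant-1$. In terms of the Yamabe invariant $Y(N)$, we have $\mathcal V(N)=|\min\{Y(N),0\}|^{m/2}$. We need three known facts.
\begin{enumerate}
\item $\mathcal V$ is subadditive under connected sums \cite{Ko}, and it does not increase under surgeries of codimension at least $3$ \cite{PY}.
\item $\mathcal V(N)=0$ if $N$ is simply connected and $m\geqslant5$ \cite{Pe}.
\item If every vertex of a triangulated closed PL manifold lies in at most $C$ simplices, then every smoothing has a metric whose sectional curvature is bounded, and whose volume is bounded by a constant times the number of simplices. The constants depend only on $m$ and $C$ \cite[Theorem A.2]{MW}.
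\end{enumerate}

\begin{prop}\label{vol}
The manifolds of Proposition \ref{hyp} satisfy $\mathcal V(M_n)\leqslant Cn$.
\end{prop}

\begin{proof}
Let $Q_n^\circ$ be the complement of an open disc in $Q_n$. Since it is $3$-connected, it is built from a disc by attaching handles of index at least $4$. The same is then true of $Q_n^\circ\times[0,1]$, whose boundary is $Q_n\#\overline{Q_n}$. Removing a handle of index $d$ changes the boundary by a surgery of codimension $d$. So $M_n$ is obtained from $M_n\#Q_n\#\overline{Q_n}$ by surgeries of codimension at least $4$. The three facts above give
\[
\mathcal V(M_n)\leqslant\mathcal V(M_n\#Q_n)+\mathcal V(\overline{Q_n})=\mathcal V(M_n\#Q_n)\leqslant Cn.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Let $\alpha_1$ be the class of a closed complex hyperbolic surface, which is aspherical and has nonzero signature. Since $s_l(\alpha_l)\neq0$ for all $l$, Thom's theorem shows that $\Omega_*^{\mathrm{SO}}\otimes\Q=\Q[\alpha_1,\alpha_2,\dots]$. In dimension $4j$, the signature vanishes on every monomial except $\alpha_1^j$. Since $\mathfrak p$ is not a multiple of the signature, it is nonzero on some monomial $\alpha_l\beta$ with $l\geqslant2$.

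A nonzero multiple of $\beta$ is represented by a fixed product $N$ of closed aspherical manifolds, possibly a point. Let $M_n$ be the manifolds of Proposition \ref{hyp} in dimension $4l$. Then $M_n\times N$ is aspherical, and $\mathfrak p(M_n\times N)$ is a fixed nonzero multiple of $2^n$. Take the product of a metric given by Proposition \ref{vol} with a fixed metric on $N$. After rescaling by a fixed factor, it has $\Sc\geqslant-1$ and volume at most $Cn$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Bc}]
In dimension $i\geqslant8$, the $\Ah$-genus is not a multiple of the signature. Indeed, it is nonzero on a power of a K3 surface, but it vanishes on $\mathbb{HP}^2\times(\mathbb{CP}^2)^{i/4-2}$, which has signature $1$. Let $M_n$ be given by Theorem \ref{B} in dimension $i$ for $\mathfrak p=\Ah$. Let $H$ be a closed oriented hyperbolic $(m-i)$-manifold, or a point if $m=i$.

The projection $M_n\times H\to H$ sends $\Ah^{[i]}(T(M_n\times H))\cap[M_n\times H]$ to $\Ah(M_n)[H]$, and it does not increase simplicial norms. Since $\norm{[H]}_{\ell^1}>0$, the rescaled products $M_n\times H$ have the required properties.
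\end{proof}

\end{document}
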